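# Universal flux estimates and the Bernstein property for isotropic elliptic equations up to dimension seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $\operatorname{div}(\Phi'(|\nabla u|^2)\nabla u)=0$, with no bound on the solution and no restriction on the rate at which ellipticity degenerates at infinity. Under a one-sided non-oscillation condition on $\Phi$, we prove that for $2\le n\le7$ all entire solutions are affine if and only if $t\Phi'(t^2)$ is bounded. Thus the Bernstein theorem for minimal graphs extends, in its full range of dimensions, to radial integrands of linear growth, and the converse of Nitsche's criterion holds. The result follows from a pointwise continuity estimate for the flux which is independent of the solution.

## 1. Introduction

This paper deals with the equation
$$\operatorname{div}\big(\Phi'(|\nabla u|^2)\nabla u\big)=0. \tag{1.1}$$
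Cavaterra, Dipierro, Farina, Gao and Valdinoci [CDFGV] proved pointwise gradient bounds and rigidity results for such operators, with general sources, for solutions in $W^{1,\infty}(\mathbb R^n)$. In that class the behavior of $\Phi$ at infinity plays no role. We ask what remains, in the absence of sources, when nothing is assumed about the size of the solution.

We say that (1.1) has the *Bernstein property* in $\mathbb R^n$ if all its entire solutions are affine. The minimal surface equation has this property for $n\le7$, by the work of Bernstein, De Giorgi, Almgren and Simons (see [G]), and fails to have it for $n\ge8$ [BDG]. For uniformly elliptic parametric integrands, the property holds when $n\le3$, and when $n\le7$ if the integrand is close to the area [J, Si, CL]. It can fail when $n=4$ [MY].

For general $\Phi$, the question has been studied in the plane. Nitsche and Nitsche [NN] gave an integral criterion for the existence of non-affine entire solutions. Positive results, under further conditions on the equation or on the solution, are in [FSV, BF1, BF2, BF3]. Bildhauer and Fuchs raise the question for integrands of linear growth in [BF2] and, as the generalized Bernstein problem, in [BF4, §6].

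Our setting is the following. We take $\Phi\in C^{3,\alpha}_{\rm loc}([0,\infty))$ and define
$$a(t):=t\Phi'(t^2),\qquad A(\xi):=\Phi'(|\xi|^2)\xi .$$
The field $A(\nabla u)$ is the *flux* of $u$. Two assumptions are always in force.

**Assumption A.** $a'(t)>0$ for all $t\ge0$.

**Assumption B.** There is $C_0\ge0$ such that $t\,a''(t)\le C_0\,a'(t)$ for all $t\ge1$.

Assumption A is ellipticity. Assumption B holds whenever $a$ is concave for large $t$, and it puts no lower bound on $a'$. Solutions are of class $C^2$, hence $C^3$ by Schauder theory. The function $a$ is bounded exactly when the integrand $\Phi(|\xi|^2)$ has linear growth.

**Theorem 1.1.** *Let $n\le7$ and let $a$ be bounded. There is a modulus of continuity $\omega$, depending only on $n$ and $\Phi$, such that every solution of (1.1) in $B_R(x)$ satisfies*
$$|A(\nabla u(y))-A(\nabla u(x))|\le\omega\Big(\frac{|y-x|}{R}\Big)\qquad\text{for all }y\in B_R(x).$$

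In particular, $|\nabla u(x)|\le T$ implies $|\nabla u|\le2T$ in $B_{cR}(x)$, with $c=c(n,\Phi,T)>0$, whatever the oscillation of $u$.

**Theorem 1.2.** *Let $2\le n\le7$. Equation (1.1) has the Bernstein property in $\mathbb R^n$ if and only if $a$ is bounded.*

This covers $a(t)=\int_0^t(1+\tau^2)^{-\mu/2}d\tau$ for every $\mu>1$, although only $\mu=3$ gives a uniformly elliptic parametric integrand. It also covers $a(t)=\tanh t$, and fluxes that saturate logarithmically. In higher dimensions we extend a theorem of Farina [Fa] on minimal graphs.

**Theorem 1.3.** *Let $n\ge8$ and let $a$ be bounded. An entire solution of (1.1) with $n-7$ partial derivatives bounded on one side is affine.*

By [BDG], the number $7$ cannot be increased in any of these statements. We do not prove that the Bernstein property fails in $\mathbb R^8$ for *every* $\Phi$, and we do not know whether Assumption B can be removed.

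The results rest on a compactness theorem. We call a sequence $(u_j)$ *admissible* if $u_j$ solves (1.1) in $B_{R_j}$ with $R_j\to\infty$. When $n\ge8$ we also require $\nabla u_j\cdot f_i\ge-L$, for a constant $L$ and linearly independent vectors $f_1,\dots,f_{n-7}$ not depending on $j$.

**Theorem 1.4.** *Let $a$ be bounded. Every admissible sequence has a subsequence whose fluxes converge locally uniformly to a constant vector.*

The usual proofs for minimal graphs use the monotonicity formula or the Harnack inequality on the graph, and neither is available here. We study instead the set $S$ where $|\nabla u_j|$ blows up, in the spirit of the divergence sets of Jenkins and Serrin [JS]. We show that $S$ consists of complete calibrated hypersurfaces, which are flat by Simons' theorem. We then exclude solutions in the slabs and half-spaces that remain.

Several ingredients have precedents:

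- The integration by parts in Lemma 2.1 follows an idea of Fonseca and Fusco [FF].
- De Giorgi iteration on the tilt of a hypersurface appears in [B].
- Maximum principles for blow-up sets were introduced by White [W], and the measure estimate in Corollary 4.2 is in the spirit of [Sa].
- The last step of Section 6 is related to the half-space theorems in [EW, DMYZ].

Section 2 contains an $\varepsilon$-regularity lemma, and Section 3 introduces the blow-up set. Section 4 is devoted to a $P$-function argument, and Section 5 to the flatness of $S$. The theorems are proved in Sections 6 and 7.

## 2. Structural computations and $\varepsilon$-regularity

Until Section 7 we normalize $a(\infty)=1$. Adding dummy variables, we assume $n\ge3$. Set $s(t):=1-a(t)$ and $K(t):=ta'(t)/a(t)$. By Assumption B, $t^{-C_0}a'(t)$ is nonincreasing for $t\ge 1$. Hence
$$ta'(t)\le C\big(a(t)-a(t/2)\big)\le Cs(t/2)\quad(t\ge2),\qquad tK'\le(1+C_0)K\quad(t\ge1). \tag{2.1}$$
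In particular $K(t)\to0$ as $t\to\infty$.

For a solution $u$ we write
$$t=|\nabla u|,\qquad \nu=\nabla u/t,\qquad \Pi=I-\nu\otimes\nu,\qquad M=D^2u,\qquad X=A(\nabla u).$$
Then $DA=\frac at(\Pi+K\nu\otimes\nu)$, and the equation reads
$$\operatorname{tr}(\Pi M\Pi)+K\,M\nu\cdot\nu=0. \tag{2.2}$$
For every unit vector $e$,
$$1-X\cdot e\ge\max\{s(t),\,\tfrac12|X-e|^2\}. \tag{2.3}$$
If $h:\mathbb R\to[0,1]$ is Lipschitz and nondecreasing, the divergence theorem gives the first inequality below. The second follows from it by the coarea formula:
$$\int_{B_R}a(t)|\nabla h(u)|\le|\partial B_R|,\qquad \int_{\{u=z\}\cap B_R}a(t)\,d\mathcal H^{n-1}\le|\partial B_R|\ \text{ for a.e. }z. \tag{2.4}$$

**Lemma 2.1.** *Let $\Psi\in C^2(\mathbb R^n)$ be convex and let $\eta$ be a test function. With $D\Psi$, $D^2\Psi$ and $DA$ evaluated at $\nabla u$,*
$$\int\operatorname{tr}(D^2\Psi\,M\,DA\,M)\,\eta^2\le\int4\operatorname{tr}(D^2\Psi\,DA^{-1})|\nabla\eta|^2+2|D\Psi||D^2\eta^2|.$$

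*Proof.* Test $\operatorname{div}\partial_kX=0$ with $\Psi_k(\nabla u)\eta^2$, and integrate by parts in $x_k$ the term containing $\nabla\eta^2$. The left side above then equals
$$\int\operatorname{tr}(D^2\Psi\,M)\,X\cdot\nabla\eta^2+\int (D^2\eta^2)D\Psi\cdot X.$$
Conclude using $|X|\le1$ and $\operatorname{tr}(D^2\Psi\,M)^2\le\operatorname{tr}(D^2\Psi\,M\,DA\,M)\operatorname{tr}(D^2\Psi\,DA^{-1})$. ∎

Given $T\ge1$, fix a smooth convex radial function $m(\xi)\ge\max\{T,|\xi|\}$, with $m=|\xi|$ for $|\xi|\ge2T$ and $D^2m>0$ for $|\xi|<2T$. For bounded $t$, (2.2) gives $|M|\le C|\Pi M|$. Therefore
$$\operatorname{tr}(D^2m\,M\,DA\,M)\ge c\,\mathcal A^2,\qquad\text{where }\mathcal A:=|M|\,1_{\{t\le4T\}}+t^{-1}|\Pi M\Pi|\,1_{\{t\ge T\}}. \tag{2.5}$$
Where $t\ge T$, the same holds with $|\xi|$ in place of $m$. Taking $\Psi=m$ in Lemma 2.1, every solution in $B_2$ satisfies
$$\int_{B_1}|\nabla\min\{t,T\}|^2\le C(T). \tag{2.6}$$

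For a unit vector $e$ and $\theta\in(0,\frac14]$, set
$$\varrho_1(\xi):=\frac{|\xi|}T-1,\qquad\varrho_2(\xi):=\frac1\theta\Big(1-\frac{\xi\cdot e}{m(\xi)}\Big)-1.$$
We have $\varrho_2(\xi)\le0$ if $A(\xi)$ is close enough to $e$. Conversely, $\varrho_2(\xi)\le1$ implies $|\xi|\ge T/2$ and $\xi\cdot e\ge(1-2\theta)|\xi|$.

**Lemma 2.2.** *Let $\varrho\in\{\varrho_1,\varrho_2\}$. There is $\varepsilon=\varepsilon(n,\Phi,T,\theta)>0$ with the following property. Let $u$ solve (1.1) in an open set $U$, and let $E:=\{x\in U:\varrho(\nabla u)>0\}$. If*
$$\mathcal H^{n-2}(\overline E\cap\partial U\cap B_1)=0\qquad\text{and}\qquad|E\cap B_1|\le\varepsilon,$$
*then $\varrho(\nabla u)\le1$ in $U\cap B_{1/2}$.*

*Proof.* Suppose first that $U\supset B_1$. Let $y(\lambda):=|\{\varrho(\nabla u)>\lambda\}\cap B_{1-\lambda/2}|$ and $0\le\lambda<\lambda+\delta\le1$. Let $\eta$ be a standard cutoff between $B_{1-(\lambda+\delta)/2}$ and $B_{1-\lambda/2}$.

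Define $\Psi$ as a smooth average, over $\mu\in(\lambda,\lambda+\delta/3)$, of the convex functions
$$\big(|\xi|-(1+\mu)T\big)^+\ \text{ if }\varrho=\varrho_1,\qquad\big((1-(1+\mu)\theta)\,m(\xi)-\xi\cdot e\big)^+\ \text{ if }\varrho=\varrho_2.$$
Then $\Psi=0$ on $\{\varrho\le\lambda\}$, $|D\Psi|\le C$, and $|D^2\Psi|\le C\delta^{-1}(1+|\xi|)^{-1}$. Moreover $D^2\Psi\,\xi=0$ for $|\xi|\ge2T$, so that $\operatorname{tr}(D^2\Psi\,DA^{-1})\le C/\delta$. On $\{\varrho\ge\lambda+\delta/3\}$, up to an affine function, $\Psi$ equals $|\xi|$ or a multiple $\ge\frac12$ of $m$. Lemma 2.1 and (2.5) give
$$\int_{\{\varrho(\nabla u)\ge\lambda+\delta/3\}}\mathcal A^2\eta^2\le C\delta^{-3}y(\lambda). \tag{2.7}$$

This does not control all derivatives of $\nu$, but it does control the sign changes of $\partial_\omega u$ along lines parallel to $\omega$. If $\varrho=\varrho_1$, let $\mathcal D:=S^{n-1}$. If $\varrho=\varrho_2$, let $\mathcal D$ be the cap of unit vectors $\omega$ such that $\omega\cdot\xi>0$ whenever $|\xi|\ge2T$ and $\varrho(\xi)\le\lambda+\delta/3$.

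Let $h$, $\rho$ and $H_\gamma$ increase linearly from $0$ to $1$ on $[2T,4T]$, $[\lambda+\delta/3,\lambda+\delta]$ and $[0,\gamma]$ respectively, and be constant elsewhere. For $\omega\in\mathcal D$ put
$$g_\omega:=\eta\,\big[h(t)H_\gamma(-\nu\cdot\omega)+(1-h(t))\,\rho(\varrho(\nabla u))\big].$$
This function vanishes where $\varrho(\nabla u)\le\lambda+\delta/3$. Where $|\nu\cdot\omega|\le\gamma$ we have
$$|\partial_\omega(\nu\cdot\omega)|=t^{-1}|M\omega\cdot\Pi\omega|\le t^{-1}\big(|\Pi M\Pi|+\gamma|M|\big),$$
and for fixed $\nu$ these directions $\omega$ have measure at most $C\gamma$. By (2.7) and the Cauchy–Schwarz inequality,
$$\limsup_{\gamma\to0}\int_{\mathcal D}\int|\partial_\omega g_\omega|\,dx\,d\omega\le C\delta^{-3}y(\lambda).$$

At each point counted by $y(\lambda+\delta)$, and for small $\gamma$, we have $g_\omega=1$ for all $\omega$ in a cap of radius $c\delta$ contained in $\mathcal D$. The only case to check is $\varrho=\varrho_2$ and $t\ge2T$. There $\nu$ lies at angular distance at least $2\theta\delta/3$ from the cone dual to $\mathcal D$, so $\nu\cdot\omega\le-c\delta$ on such a cap.

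The Loomis–Whitney inequality in oblique coordinates states that
$$|\det(\omega_1,\dots,\omega_n)|\;\big|\{g_{\omega_1}=\dots=g_{\omega_n}=1\}\big|^{n-1}\le\prod_{k=1}^n\int|\partial_{\omega_k}g_{\omega_k}|.$$
Take the power $1/(n-1)$, integrate over $\mathcal D^n$, and use Hölder's inequality. We obtain
$$y(\lambda+\delta)\le C\delta^{-C}y(\lambda)^{n/(n-1)}.$$
De Giorgi's iteration gives $y(1)=0$ if $y(0)$ is small.

For general $U$, the compact set $N:=\overline E\cap\partial U\cap\operatorname{supp}\eta$ is $\mathcal H^{n-2}$-null. By [HP, §3] there are smooth $0\le\zeta_k\le1$, vanishing near $N$ and equal to $1$ outside shrinking neighborhoods of $N$, with $\int|\nabla\zeta_k|^2+|D^2\zeta_k|\to0$. Repeat the argument with $\eta\zeta_k$, letting $\gamma\to0$ and then $k\to\infty$. ∎

Since (1.1) is invariant under $u\mapsto u(x_0+r\,\cdot)/r$, the lemma applies in every ball.

## 3. The blow-up set

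Let $(u_j)$ be admissible. Using (2.6), we always pass to a subsequence such that:

- $X_j\rightharpoonup X$ weakly-$*$;
- $t_j\to t_\infty\in[0,\infty]$ a.e., with $\min\{t_\infty,T\}\in W^{1,2}_{\rm loc}$ for every $T$;
- $\sup_Bt_j$ converges in $[0,\infty]$ for every rational ball $B$.

Define the closed set
$$S:=\Big\{p:\ \sup_{B_r(p)}t_j\to\infty\text{ for all }r>0\Big\},\qquad\Omega:=\mathbb R^n\setminus S.$$
On each component of $\Omega$, after subtracting constants, $u_j$ converges in $C^2_{\rm loc}$ to a solution. We call $p\in S$ *regular* if there is a unit vector $e_p$ such that
$$\lim_{r\to0}\ \limsup_{j\to\infty}\ \sup_{B_r(p)}|X_j-e_p|=0.$$
The map $p\mapsto e_p$ is continuous. Let $Z$ be the set of non-regular points of $S$.

The dimension enters only through the next lemma.

**Lemma 3.1.** *Let $w_j$ be bounded in $BV_{\rm loc}$ and converge to $w$ in $L^1_{\rm loc}(\mathbb R^n)$. Suppose that the measures $|Dw_j|-X_j\cdot Dw_j$ tend to zero locally. Then $w$ is a nondecreasing function of $x\cdot e$ for some unit vector $e$, and*
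$$\int\eta\,|Dw|\le-\int w\,X\cdot\nabla\eta\qquad\text{for all }0\le\eta\in C_c^\infty(\mathbb R^n). \tag{3.1}$$

*Proof.* Inequality (3.1) follows from lower semicontinuity and $\operatorname{div}X_j=0$. Let $w'-w$ have compact support, and let $\eta=1$ near that support. The right side of (3.1) is unchanged when $w'$ replaces $w$, so it is at most $\int\eta|Dw'|$. Hence $w$ has least gradient, and its superlevel sets minimize perimeter [BDG]. It suffices to show that the nontrivial ones are half-spaces, since nested half-spaces are parallel. For $n\le7$ this is Simons' theorem [G].

Let $n\ge8$. By (2.3) and $X_j\cdot f_i\ge-|L|/t_j$, the negative part of $f_i\cdot Dw_j$ tends to zero. So each superlevel set is monotone in the directions $f_i$, and so is any of its tangent cones $\mathcal C$ at infinity.

The normal component $h\ge0$ of $f_i$ is bounded and solves $\Delta h=-|\mathrm{II}|^2h$ on the regular part of the link of $\partial\mathcal C$. The singular set has codimension at least seven, so integration gives $|\mathrm{II}|^2h=0$. The regular part of $\partial\mathcal C$ is connected [BG]. Thus either $\mathcal C$ is flat or $h\equiv0$. If $h\equiv0$ for all $i$, then $\mathcal C$ is a cylinder over a minimizing cone in $\mathbb R^7$, and is again flat. The monotonicity formula concludes the proof. ∎

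**Lemma 3.2.** *If $t_\infty=\infty$ a.e., then $X_j$ converges locally uniformly to a constant unit vector.*

*Proof.* Fix a ball $B$ and set
$$h_j(z):=|\{x\in B:t_j>1,\ u_j<z\}|/|B|,\qquad w_j:=h_j(u_j).$$
By the coarea formula and (2.4), $h_j'\le C$. Hence
$$\int_{B_R}s(t_j)|\nabla w_j|\le CT\,|\{t_j\le T\}\cap B_R|+\frac{s(T)}{a(T)}|\partial B_R|.$$
Letting $j\to\infty$ and then $T\to\infty$, we see that Lemma 3.1 applies to a subsequence.

The limit $w$ is a nondecreasing function of $x\cdot e$, and its values on $B$ are uniformly distributed in $[0,1]$. So $w(x)=|\{y\in B:y\cdot e<x\cdot e\}|/|B|$ in $B$, and (3.1) gives $X=e$ in $B$. As $B$ is arbitrary, $X\equiv e$. By (2.3), $X_j\to e$ locally in measure. Lemma 2.2 with $\varrho_2$, for arbitrary $T$ and $\theta$, makes the convergence locally uniform. ∎

**Lemma 3.3.** *The set $Z$ is closed, and $\mathcal H^{n-2}(Z)=0$.*

*Proof.* We first show:
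$$\text{if }t_\infty(p+r_k\,\cdot)\to\infty\text{ locally in measure for some }r_k\to0,\text{ then }p\text{ is regular.} \tag{3.2}$$
Apply Lemma 3.2 to $u_{j(k)}(p+r_k\,\cdot)/r_k$, with $j(k)$ growing fast enough. Along a subsequence, the mean of $X\cdot e$ over $B_{r_k}(p)$ tends to $1$, for some unit vector $e$. For fixed large $k$, the mean of $X_j\cdot e$ is then close to $1$ for all large $j$. Now (2.3) and Lemma 2.2 give (3.2).

Outside an $\mathcal H^{n-2}$-null set we have $r^{2-n}\int_{B_r(p)}|\nabla\min\{t_\infty,T\}|^2\to0$ for all $T\in\mathbb N$ [EG, §2.4]. At such a point, by Poincaré's inequality, some sequence $t_\infty(p+r_k\,\cdot)$ converges locally in measure to a constant in $[0,\infty]$. If the constant is finite, Lemma 2.2 with $\varrho_1$ gives $p\notin S$. Otherwise $p$ is regular. Thus $\mathcal H^{n-2}(Z)=0$.

Near a regular point we have $\partial_eu_j\ge t_j/2$ for some $e$ and all large $j$. Let $q\in S$ lie in this neighborhood, and put
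$$\mu:=\lim_{r\to0}\ \liminf_j\ \inf_{B_r(q)}\partial_eu_j.$$
If $\mu=\infty$, then $q$ is regular by (3.2).

Suppose that $\mu<\infty$, and let $\varepsilon>0$. For small $r$ and infinitely many $j$, the function $\min\{\partial_eu_j,\mu+1\}-\mu+\varepsilon$ is nonnegative in $B_{4r}(q)$, and its infimum on $B_r(q)$ is at most $2\varepsilon$. It is a supersolution of the divergence form equation with coefficients $DA(\nabla u_j)$ on $\{\partial_eu_j<\mu+1\}$ and $I$ elsewhere. These coefficients are uniformly elliptic, because $t_j\le2\mu+2$ on the first set. By the weak Harnack inequality [GT, Theorem 8.18], $t_j\le2\mu+2$ outside a fraction $C\varepsilon$ of $B_{2r}(q)$. For small $\varepsilon$, Lemma 2.2 contradicts $q\in S$. So the regular points form a relatively open subset of $S$. ∎

## 4. $P$-function computations

**Lemma 4.1.** *Let $\phi\in C^2$, and suppose that $\phi|_S$ has a local maximum at $p$. Then $\operatorname{tr}_{\nu^\perp}D^2\phi(p)\le0$ for some unit vector $\nu$. If $p$ is regular, one can take $\nu=e_p$.*

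*Proof.* Subtracting $|x-p|^4$, we may assume that the maximum is strict on $S\cap\overline B$, for a ball $B$ centered at $p$. Since $\int_0^\infty K(e^\mu)\,d\mu=-\log a(1)$ is finite, we can define a bounded negative function $G$ by
$$G'(\lambda)=\int_0^{\lambda^+}e^{-(\lambda-\mu)/2}K(e^\mu)\,d\mu,\qquad G(+\infty)=0.$$
By construction and (2.1),
$$G''\ge-\tfrac12G'\quad\text{and}\quad G'(\lambda)\ge cK(e^\lambda)\qquad\text{for }\lambda\ge1. \tag{4.1}$$

Choose $p_j\to p$ with $t_j(p_j)\to\infty$, and then $N_j\to\infty$ with $N_jG(\log t_j(p_j))\to0$. Let $x_j$ maximize over $\overline B$ the function
$$P_j:=\phi+N_jG(\log t_j).$$
Since $P_j(x_j)\ge\phi(p)-o(1)$, we have $t_j(x_j)\to\infty$. Every limit point of $(x_j)$ therefore lies in $S$ and satisfies $\phi\ge\phi(p)$. Hence $x_j\to p$.

Drop the index $j$, and write $g=NG$, $\lambda=\log t$, $b=\Pi\nabla\lambda$ and $\alpha=\partial_\nu\lambda$. Differentiating (2.2) shows that the derivatives of $u$ are annihilated by
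$$\mathcal Lw:=\operatorname{tr}\big((\Pi+K\nu\otimes\nu)D^2w\big)+2(K-1)\,b\cdot\nabla w+tK'\alpha\,\partial_\nu w.$$
Convexity of the norm gives $\mathcal Lt\ge0$, and hence $\mathcal L(g(\lambda))\ge(g''-g')(|b|^2+K\alpha^2)$. At $x_j$ we have $\nabla\phi=-g'\nabla\lambda$. Therefore
$$0\ge\mathcal LP\ge\operatorname{tr}_{\nu^\perp}D^2\phi+K\,D^2\phi\,\nu\cdot\nu+\big(g''+(1-2K)g'\big)|b|^2+\big(K(g''-g')-tK'g'\big)\alpha^2.$$
By (4.1), the coefficient of $|b|^2$ is nonnegative for large $j$. By (2.1) and (4.1), the last term is at least
$$-CKg'\alpha^2=-CK(\partial_\nu\phi)^2/g'\ge-C/N_j.$$
Let $j\to\infty$ along a subsequence on which $\nu_j(x_j)$ converges. ∎

**Corollary 4.2.**

1. *If $\phi\in C^2$ and $\phi|_S$ has a local maximum at a regular point $p$, then $\nabla\phi(p)$ is parallel to $e_p$.*
2. *The regular points are dense in $S$.*

*Proof.* For (1), apply Lemma 4.1 to $\phi+N(\phi-\phi(p))^2$ and let $N\to\infty$.

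For (2), let $0\in S$ and $r>0$. By Lemma 3.3 it suffices to show that $\mathcal H^{n-1}(S\cap B_r)>0$. Consider the convex function
$$H(\ell):=\max_{x\in S\cap\overline B_r}\big(\ell\cdot x-\tfrac12|x|^2\big).$$
For $|\ell|<r/2$ the maximizers lie in $B_r$. Let $H$ be twice differentiable at such an $\ell$. Put $x_0:=\nabla H(\ell)\in S\cap B_r$ and $Q:=D^2H(\ell)+\varepsilon I$. Evaluating $H$ at $\ell+Q^{-1}(x-x_0)$ shows that
$$\ell\cdot x-\tfrac12|x|^2+\tfrac12Q^{-1}(x-x_0)\cdot(x-x_0)$$
has a local maximum on $S$ at $x_0$. So $Q^{-1}$ has trace at most $n-1$ on some hyperplane. Letting $\varepsilon\to0$, we find that $D^2H$ has rank at least $n-1$ a.e. in $B_{r/2}$.

The map $\nabla H$ is Lipschitz on some subset of $B_{r/2}$ of positive measure. Composing with a suitable projection onto $\mathbb R^{n-1}$ and using the coarea formula, we see that its image has positive $\mathcal H^{n-1}$ measure. ∎

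## 5. Flatness of the blow-up set

We first show that a solution with maximal flux through a minimal hypersurface has constant boundary values there.

**Lemma 5.1.** *Let $\Sigma$ be a smooth connected minimal hypersurface, with signed distance $d$. Let $v$ solve (1.1) on the side $\{d>0\}$ of a neighborhood of $\Sigma$, and be locally bounded above up to $\Sigma$. Assume that, for $\mathcal H^{n-1}$-a.e. $p\in\Sigma$,*
$$A(\nabla v(x))\to\nabla d(p)\qquad\text{as }x\to p. \tag{5.1}$$
*Then $\tau(p):=\limsup_{x\to p}v(x)\in[-\infty,\infty)$ is constant on $\Sigma$.*

Near a point $p$ satisfying (5.1), $v$ increases strictly along a cone of directions around $\nabla d(p)$. Along the interior rays of this cone issuing from $p$, it is therefore larger than $\tau(p)$ and tends to $\tau(p)$.

*Proof.* We work over a small smooth disc $D\subset\Sigma$, where $v<m$ for a constant $m$. Functions on $D$ are extended constantly along normals. Minimality gives $\Delta d\le0$.

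*A barrier.* Fix $z<m$, and let $F:=\{\tau\ge z\}\cap\overline D$, a compact set. Suppose that $\chi\in C^\infty(\overline D)$ satisfies
$$\chi<1,\qquad\chi<0\text{ on }\partial D,\qquad\Delta_\Sigma\chi>0\text{ on }F. \tag{5.2}$$
Let $W:[-1,0]\to[z,m]$ be an increasing diffeomorphism. In $V:=\{0<d<\varepsilon\chi\}$ define $w:=W(d/\varepsilon-\chi)$.

Choose a neighborhood $F'$ of $F$ on which $\Delta_\Sigma\chi\ge c>0$. The unit field $\nabla w/|\nabla w|$ has divergence $\Delta d-\varepsilon\Delta_\Sigma\chi+O(\varepsilon^2)$, and $|\nabla w|=\varepsilon^{-1}W'\sqrt{1+\varepsilon^2|\nabla\chi|^2}$. By (2.1), over $F'$ and for small $\varepsilon$,
$$\operatorname{div}A(\nabla w)\le-\tfrac c2\varepsilon+C\|W''\|_\infty\,\varepsilon^{-1}s(c'/\varepsilon),$$
with constants independent of $\varepsilon$. This is negative for a sequence $\varepsilon\to0$, provided that
$$W\text{ is affine,}\qquad\text{or}\qquad\liminf_{t\to\infty}t^2s(t)=0. \tag{5.3}$$

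For small $\varepsilon$ we have $v<z<w$ in the part of $V$ not lying over $F'$, and $v<m=w$ on $\partial V\setminus\Sigma$. Test the equations with $(v-w)^+\zeta$, where $\zeta:=\min\{(d/\delta-1)^+,1\}$. Monotonicity of $A$ gives
$$\int_V(v-w)^+\zeta\operatorname{div}A(\nabla w)\ge\frac1\delta\int_{V\cap\{\delta<d<2\delta\}}(v-w)^+\big(A(\nabla v)-A(\nabla w)\big)\cdot\nabla d.$$
By (5.1), the right side has nonnegative lower limit as $\delta\to0$. Hence $v\le w$ in $V$. Under (5.2) and (5.3) we conclude that
$$\tau(p)\le W(-\chi(p))\qquad\text{wherever }\chi(p)>0. \tag{5.4}$$

*Case 1: $\liminf t^2s(t)=0$.* Let $z>\inf_D\tau$ and $p\in D$. Solve $-\Delta_\Sigma\chi_0=\psi$ with zero boundary values, where $\psi\ge0$ is nonzero and supported in $\{\tau<z\}$. Add a small negative strictly subharmonic function and rescale. This gives $\chi$ satisfying (5.2), with $\chi(p)>0$. Since $W$ is arbitrary, (5.4) yields $\tau(p)\le z$. Thus $\tau$ is constant on $D$.

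*Case 2: $s(t)\ge ct^{-2}$ for $t\ge1$.* Put $g:=1-A(\nabla v)\cdot\nabla d$ and $Q(h):=\int_{\{d=h\}}g\eta^2$, where $\eta\in C_c^\infty(D)$. Then $Q(0^+)=0$. The divergence theorem for $(\nabla d-A(\nabla v))\eta^2$, with (2.3), gives $Q(h)\le C\int_0^h\sqrt Q$. Hence $Q(h)\le Ch^2$. By Fatou's lemma, on a.e. normal line,
$$\liminf_{\delta\to0}\frac1{|\log\delta|}\int_\delta^{h_0}\frac g{h^2}\,\frac{dh}h<\infty.$$
Jensen's inequality then gives $\int_0^{h_0}g^{-1/2}dh=\infty$. Near the foot of a.e. such line we have $\partial_hv\ge|\nabla v|/2\ge cg^{-1/2}$, by (2.3). So $\tau=-\infty$ a.e., and $F$ is a null set for every $z$.

Given $p\in D$, take a smooth $\chi_0\le\frac12$ with $\chi_0(p)=\frac12$ and $\chi_0=-\frac12$ on $\partial D$. Solve $\Delta_\Sigma\chi_1=(1+\|\Delta_\Sigma\chi_0\|_\infty)\psi$ with zero boundary values, where $0\le\psi\le1$ is smooth and equals $1$ on $F$. If the support of $\psi$ has small measure, then $|\chi_1|\le\frac14$. Apply (5.4) with $\chi=\chi_0+\chi_1$ and $W$ affine. We get $\tau(p)\le\frac34m+\frac14z$. Letting $z\to-\infty$ gives $\tau\equiv-\infty$. ∎

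**Lemma 5.2.** *Suppose that level sets $\{u_j=z_j\}$ converge, in the Kuratowski sense, to a set $\Gamma$ containing a regular point $p$. Then, near $p$, $\Gamma$ is a smooth minimal hypersurface contained in $S$, with normal $e_x$.*

*Proof.* Take $p=0$ and $e_p=e_n$. We work in a neighborhood where all points of $S$ are regular and $|X_j-e_n|\le1/100$ for large $j$.

*Step 1.* For $q\in S$ near $0$ and $y'$ near $0$,
$$\text{there is }(y',y_n)\in S\text{ with }|y_n-q_n|\le|y'-q'|. \tag{5.5}$$
Indeed, minimize $|x'-y'|+\sqrt{\varepsilon^2+(x_n-q_n)^2}$ over $S$. Where $x'\ne y'$, the gradient of this function makes an angle of at least $\pi/4$ with $\pm e_n$. By Corollary 4.2(1), the minimizer has $x'=y'$. Compare with $x=q$ and let $\varepsilon\to0$.

*Step 2.* A Lipschitz graph contained in $S$, with upward normal $e_x$ a.e., is smooth and minimal. Indeed, the flux of $X_j$ through it tends to its area, and is at most the area of any graph with the same boundary.

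*Step 3.* Suppose that $q\in S$ and that the open vertical segment of length $3h$ above $q$ lies in $\Omega$. By (5.5), the function
$$\sigma(x'):=\max\{x_n\le q_n+h:(x',x_n)\in S\}$$
is $1$-Lipschitz near $q'$, with $\sigma(q')=q_n$, and a collar above its graph lies in $\Omega$. We call this graph a *face*.

By Corollary 4.2(1), any paraboloid touching the face from above has normal $e_x$ at the contact point. At a point of differentiability of $\sigma$, the gradient is a limit of slopes of paraboloids touching nearby. So the normal is $e_x$ a.e., and the face is smooth and minimal by Step 2.

Lemma 5.1 applies to the limit $v$ of $u_j-c_j$ in the collar, which is increasing in $x_n$. Thus $v>\tau$ near the face and $v\to\tau$ at each of its points. In particular, *no level set of $v$ accumulates at the face*. The symmetry $u\mapsto-u(-\,\cdot)$ gives the same conclusions for segments below $q$.

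*Step 4.* Near $0$, $\Gamma$ is the graph of a Lipschitz function $\ell$, with normal $e_x$ at points of $\Gamma\cap S$. Let $U:=\{x':(x',\ell(x'))\in\Omega\}$, an open set. Let $\sigma^-(x')\le\ell(x')\le\sigma^+(x')$ be the heights of the nearest points of $S$ below and above $\Gamma$, taken infinite if there are none.

We claim that $\sigma^\pm(x_k')\to\ell(y')$ whenever $U\ni x_k'\to y'\notin U$. Suppose instead that $\sigma^+(x_k')\ge\ell(x'_k)+3h$ for some small $h>0$. By (5.5), a vertical segment above $(y',\ell(y'))$ lies in $\Omega$, so this point belongs to a face. The points $(x_k',\ell(x_k'))$ lie in its collar, and $v$ takes the same value $\lim(z_j-c_j)$ at all of them. This contradicts Step 3. The argument for $\sigma^-$ is symmetric.

So $\sigma^\pm$ are continuous near $0$. They describe faces over $U$ and agree with $\ell$ elsewhere. Hence they are Lipschitz, and minimal by Step 2. They are ordered and agree at $0$, so they coincide by the strong maximum principle. Thus $U$ is empty near $0$. ∎

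**Proposition 5.3.** *If $S\ne\emptyset$, there are a unit vector $e$ and $-\infty\le\alpha\le\beta\le\infty$ such that $S=\{\alpha\le x\cdot e\le\beta\}$, and $e_p=e$ at every regular point.*

*Proof.* Let $p$ be regular. Choose $z_j=u_j(p)+o(1)$ satisfying (2.4) for all integers $R<R_j$. Along a subsequence, the sets $\{u_j=z_j\}$ converge to some $\Gamma\ni p$. By Lemma 5.2, $\Sigma:=\Gamma\cap S\setminus Z$ is a smooth hypersurface, closed in $\mathbb R^n\setminus Z$ and oriented by $e_x$. By (2.4), $\mathcal H^{n-1}(\Sigma\cap B_R)\le|\partial B_R|$.

The boundary of the current defined by $\Sigma$ is a locally flat $(n-2)$-chain supported in the $\mathcal H^{n-2}$-null set $Z$. It therefore vanishes [Fe, 4.1.20]. So there is $w\in BV_{\rm loc}(\mathbb R^n)$ with $Dw=e_x\,\mathcal H^{n-1}|_\Sigma$. Since $X_j\to e_x$ on $\Sigma$, Lemma 3.1 applies with $w_j=w$. Hence $S\supset\overline\Sigma$ contains the hyperplane through $p$ orthogonal to $e_p$.

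If $p'$ is another regular point, with associated function $w'$, Lemma 3.1 applied to $w+w'$ gives $e_{p'}=e_p=:e$. By Corollary 4.2(2), $S$ is a union of hyperplanes orthogonal to $e$.

It remains to exclude that a component $U$ of $\Omega$ is a slab of finite width. Let $v$ be the limit solution in $U$. Its flux tends to $e$ at every point of $\partial U\setminus Z$, and $|U\cap B_R|=o(R^n)$. Lemma 2.2 with $\varrho_2$, applied in large balls, gives $|\nabla v|\ge T/2$ in $U$ for every $T$. This is absurd. ∎

## 6. Proof of Theorem 1.4

The main point is to show that no component of $\Omega$ is a half-space. Suppose the contrary. After a translation and possibly the symmetry $u\mapsto-u(-\,\cdot)$, the component is $H:=\{x\cdot e>0\}$, with $e$ as in Proposition 5.3. We call the limit solution $v$ in $H$ a *half-space limit*. Its flux tends to $e$ at every point of $\partial H\setminus Z$. We write $B_R^+:=B_R\cap H$.

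**Lemma 6.1.** *There is $\delta_0>0$ such that, for every half-space limit $v$ and every $k\in\mathbb R$,*
$$|\{v>k\}\cap B_4^+|\le\delta_0\quad\Longrightarrow\quad v\le k+1\text{ in }B_2^+.$$
*If $v\to0$ at a.e. point of $\partial H$, the same holds for $-v$ and $k\ge0$.*

*Proof.* Let $\psi:=\min\{(\pm v-l)^+,h\}$, with $l\ge k$, and let $\eta\ge0$ be a cutoff. Test (1.1) with $\psi\eta\min\{(x\cdot e/\delta-1)^+,1\}$ and let $\delta\to0$. For $+v$ the boundary term has the favorable sign, since the flux tends to $e$. For $-v$ it vanishes. In both cases
$$\int\eta\,a(|\nabla v|)|\nabla\psi|\le\int\psi|\nabla\eta|.$$
Since $t\le1+ta(t)/a(1)$, it follows that
$$\int_H|\nabla(\psi\eta)|\le C(1+h\|\nabla\eta\|_\infty)\,|\{\pm v>l\}\cap\operatorname{supp}\eta|.$$
Let $y_i$ be the measure of $\{\pm v>k+1-2^{-i}\}\cap B^+_{2+2^{1-i}}$. Taking $h=2^{-i-1}$, the Sobolev inequality in $H$ gives $y_{i+1}\le(C2^iy_i)^{n/(n-1)}$. Hence $y_i\to0$ if $y_0$ is small. ∎

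Taking $k$ large, we see that half-space limits are locally bounded above up to $\partial H$. So Lemma 5.1 applies to them.

**Step 1: rescalings.** Let $v$ be a half-space limit, and let $v_k:=v(y_k+r_k\,\cdot)/r_k$, with $y_k\in\partial H$ and $r_k>0$. Given $\delta_k\downarrow0$, rescale $u_{j(k)}-c_{j(k)}$ in the same way, with $j(k)$ large. We obtain an admissible sequence $\tilde u_k$ such that
$$\|\tilde u_k-v_k\|_{C^1(B_k\cap\{x\cdot e\ge\delta_k\})}+\int_{B_k\cap\partial H}|\tilde X_k-e|\le\frac1k.$$
After passing to a subsequence, its blow-up set $\tilde S$ contains $\partial H$. By Proposition 5.3, $\tilde S=\{\tilde\alpha\le x\cdot e\le\tilde\beta\}$, with the same normal $e$.

Suppose now that $y_k=0$ and $r_k\to\infty$. We claim that $\tilde\beta=0$. Otherwise $A(\nabla v_k)\to e$ a.e. in some $B_r^+$. Lemma 2.2 with $U=H$ then gives $|\nabla v|\ge T/2$ in $B^+_{rr_k/2}$, for every $T$ and all large $k$. This is impossible.

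It follows that $|\nabla v(he)|$ is bounded for $h\ge1$. Thus a subsequence of $v(r_k\,\cdot)/r_k$ converges locally uniformly in $H$ to a half-space limit $v_\infty$, and $|v_\infty(he)|\le Ch$ for all $h>0$.

The constant $\tau$ of Lemma 5.1 is therefore finite for $v_\infty$. Replacing $v$ by $v_\infty-\tau$, we assume from now on that $v\to0$ at every regular point of $\partial H$.

**Step 2: the number $\Lambda:=\inf_Hv(x)/(x\cdot e)$ is finite.** Otherwise there are $y_k$ and $r_k$ with $v_k(e)\to-\infty$. Choose $\delta_k$ so small that $|v_k(y+\delta_ke)|\le1$ for all $y\in B_4\cap\partial H$ outside a set of measure $1/k$. Let $\tilde u_k$ be as in Step 1.

For a.e. $y$, the segment from $y$ to $y+4e$ avoids the non-regular points of $\tilde S$. It is then covered by finitely many balls in which, for large $k$, either $\nabla\tilde u_k$ is bounded or $\partial_e\tilde u_k>0$. So $\partial_e\tilde u_k\ge-C(y)$ on the segment. Consequently there is $N$ such that $|\{v_k<-N\}\cap B_4^+|\le\delta_0$ for all large $k$. Lemma 6.1 gives $v_k(e)\ge-N-1$, a contradiction.

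**Step 3: improving $\Lambda$.** By Step 1, a sequence $v_k=v(r_k\,\cdot)/r_k$ with $r_k\to\infty$ converges to a half-space limit $v_\infty\ge\Lambda\,x\cdot e$. The flux of $v_\infty$ tends to a unit vector at a.e. boundary point, so $v_\infty$ is not affine. By the strong maximum principle, $v_\infty>\Lambda\,x\cdot e$ in $H$.

For $y\in\overline B_1\cap\partial H$, consider
$$w(x):=\Lambda\,x\cdot e+\gamma\big(\exp(-N|x-y-e|^2)-\exp(-N)\big)\qquad\text{in }\{\tfrac12<|x-y-e|<1\}.$$
The equation is uniformly elliptic for $|\xi|\le|\Lambda|+1$. So $w$ is a strict subsolution when $N$ is large and $\gamma$ is small. For $\gamma$ small, independently of $y$ and of large $k$, we also have $w\le v_k$ on both boundary spheres. Hence $w\le v_k$ in the annulus, and
$$v_k(y+he)\ge(\Lambda+c)h\qquad\text{for }|y|\le1,\ 0<h\le\tfrac12,$$
with $c>0$. Scaling back and letting $k\to\infty$ gives $v\ge(\Lambda+c)\,x\cdot e$ in $H$. This contradicts the definition of $\Lambda$. Therefore half-space limits do not exist.

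**Step 4: conclusion.** By Proposition 5.3, every admissible sequence has $S=\mathbb R^n$ or $S=\emptyset$. In the first case a.e. point is regular, so $t_\infty=\infty$ a.e. and Lemma 3.2 applies.

In the second case $u_j-c_j$ converges in $C^2_{\rm loc}$ to an entire solution $u$. The sequence $u(j\,\cdot)/j$ is admissible, and its flux at the origin is a fixed vector of length less than $1$. By the first case, its blow-up set is not $\mathbb R^n$, so it is empty. Thus $\nabla u$ is bounded in $\mathbb R^n$. The derivatives of $u$ are then bounded entire solutions of a uniformly elliptic equation in divergence form, hence constant by the De Giorgi–Nash–Moser theorem. This proves Theorem 1.4. ∎

## 7. Proofs of Theorems 1.1, 1.2 and 1.3

*Proof of Theorem 1.1.* If no such modulus exists, there are solutions $u_j$ in $B_{R_j}(x_j)$ and points $y_j$ such that $r_j:=|y_j-x_j|=o(R_j)$ and $|X_j(y_j)-X_j(x_j)|\ge c>0$. The admissible sequence $u_j(x_j+r_j\,\cdot)/r_j$ contradicts Theorem 1.4. ∎

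*Proof of Theorem 1.2.* If $a$ is bounded, let $R\to\infty$ in Theorem 1.1. The flux of an entire solution is constant, and $A$ is injective. So the solution is affine.

For the converse we use the criterion of [NN], also discussed in [BF2]. It states that a regular elliptic equation of the form (1.1) has non-affine entire solutions in $\mathbb R^2$ if
$$\int_1^\infty\frac{1+r\lambda(r)}{2+r\lambda(r)}\,\frac{dr}r=\infty,\qquad\text{where }\lambda:=\frac{2\Phi''}{\Phi'}.$$
Here $1+t^2\lambda(t^2)=K(t)$. The first inequality in (2.1) does not require $a$ to be bounded, and it shows that $K$ is bounded. The integral is therefore comparable to $\int_1^\infty K\,dt/t=\log(a(\infty)/a(1))$, which diverges when $a$ is unbounded. Adding dummy variables gives non-affine entire solutions for every $n\ge2$. ∎

*Proof of Theorem 1.3.* The sequence $u_j:=u$ is admissible. By Theorem 1.4, $A(\nabla u)$ is constant, so $u$ is affine. ∎
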